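\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=purple,citecolor=violet]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notations}
\newtheorem*{idea}{Main ideas and organization of the paper}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hP}{\widehat{P}}

\title[Toric Hermitian Poincar\'e--Einstein 4-manifolds]{Classification of toric Hermitian Poincar\'e--Einstein 4-manifolds}
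\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study toric Poincar\'e--Einstein 4-manifolds that are Hermitian and not anti-self-dual. We prove:
\begin{itemize}
\item These manifolds correspond one-to-one to pairs consisting of a polygon and a function of one variable on the boundary. The polygon is subject to explicit conditions, and the function can be prescribed freely.
\item The Chen--Teo manifold carries such metrics. They are counterparts of the Chen--Teo gravitational instantons with negative cosmological constant.
\item Exactly three toric manifolds with boundary $S^1\times S^2$ occur. One of them has no Ricci-flat counterpart.
\end{itemize}
The proof integrates the $SU(\infty)$ Toda equation over parts of the symplectic reduction, and then passes to a compact toric surface.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

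A \textit{Poincar\'e--Einstein manifold} is the interior of a compact manifold $\overline M$ with boundary, with an Einstein metric $h=\xi^{-2}g$, where $g$ is a metric on $\overline M$ and $\xi$ is a defining function of $\partial M$. In this paper $\overline M$ is connected and 4-dimensional. We call $h$ \textit{Hermitian} if $g$ can be chosen K\"ahler and the self-dual Weyl curvature of $h$ is not identically zero. Up to a double cover, these are the Poincar\'e--Einstein metrics of Type II, that is, those whose self-dual Weyl curvature has exactly two eigenvalues \cite{derdzinski,liliu}.

By Derdzi\'nski \cite{derdzinski}, the scalar curvature $s_g$ is then a non-zero multiple of $\xi$, and $\cK=J\nabla_g\xi$ is a Killing field. We scale so that
\[
Ric_h=-6h,\qquad s_g=12\eps\xi,\qquad \eps=\pm1 .
\]
We call $h$ \textit{toric} if a 2-torus acts effectively by Hamiltonian isometries of $g$ and $\cK$ lies in its Lie algebra $\mathfrak t$. This is automatic when $\cK$ is not periodic (Lemma \ref{lem:irrational}).

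The corresponding Ricci-flat metrics are well understood. Biquard--Gauduchon \cite{bg} classified the toric Hermitian ALF gravitational instantons, and Araneda--Lucietti \cite{al} the toric ALE ones. Li \cite{li} proved that every collapsed Hermitian non-K\"ahler gravitational instanton is toric, confirming a conjecture of Aksteiner--Andersson \cite{aa}. In particular, those with link $S^1\times S^2$ at infinity are the Kerr metrics and the Chen--Teo metrics \cite{ct}. For negative Einstein constant the closest results are the following.
\begin{itemize}
\item There are explicit finite-dimensional families, coming from the Calabi ansatz \cite{os} and from the Pleba\'nski--Demia\'nski metrics \cite{pd,aos}. They include Kerr--AdS.
\item Li--Liu \cite{liliu} formulated a Dirichlet problem in which the metric transverse to $\cK$ is prescribed on $\partial M$. They solved it on line bundles over Riemann surfaces of genus at least one, with $\cK$ rotating the fibers. See \cite{cusps} for metrics with cusps.
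\item In the anti-self-dual case, Calderbank--Singer \cite{cs} constructed toric metrics with arbitrarily many fixed points, and Chang--Liu \cite{changliu} solved a Dirichlet problem on the 4-ball.
\end{itemize}
The toric Hermitian case lies outside these existence theorems. Here the symplectic reduction has genus zero, $\xi$ may have saddle points, and the orbits of $\cK$ need not close. The most natural instance is the problem of adding a cosmological constant to the Chen--Teo metrics, recently studied by Araneda \cite{araneda}. As far as we know, no toric Hermitian Poincar\'e--Einstein manifold with three or more fixed points was known.

We give a complete classification in the toric case. To state it, put
\[
p(\xi)=\eps\xi^3+2,\qquad m(\xi)=p(\xi)/\xi,\qquad \rho(\xi)=p(\xi)^{-2}.
\]
Complete $\xi$ to affine coordinates $(\xi,y)$ on $\mathfrak t^*$ such that $d\mu=d\xi\,dy$ is the lattice area. By a \textit{polygon} we mean a compact convex polygon
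\[
P=\{0\le\xi\le X,\ y_-(\xi)\le y\le y_+(\xi)\}
\]
such that $E=P\cap\{\xi=0\}$ is an edge, all other edges are rational, and the Delzant condition holds at all vertices off $E$. The \textit{top} $P\cap\{\xi=X\}$ is a vertex or an edge. The \textit{weight} of an edge with primitive lattice vector $\mathbf e$ is $|d\xi(\mathbf e)|$. Let $z_\pm(\xi)$ be the reciprocal of the weight of the edge through $(\xi,y_\pm(\xi))$. These are positive step functions. Set
\begin{equation}\label{eq:A}
\chi=z_-+z_+,\qquad B=y_+-y_-,\qquad A(\xi)=2\xi^2\int_\xi^X\frac{m(\tau)B(\tau)}{\tau^2}\,d\tau .
\end{equation}

\begin{definition}\label{def:admissible}
A polygon $P$ is \textit{admissible} if:
\begin{itemize}
\item[(A1)] $p(X)>0$.
\item[(A2)] At each vertex off $E$, the primitive vectors $\mathbf e_1,\mathbf e_2$ along the two edges leaving it satisfy $d\xi(\mathbf e_1)+d\xi(\mathbf e_2)=-m(\xi)$.
\item[(A3)] If the top is an edge, then $\chi=m'B-mB'$ at $\xi=X$.
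\end{itemize}
Let $\cQ$ be the set of $\gamma\in H^1_{loc}([0,X))$ with $0\le\gamma\le1$ and $\gamma(0)=0$. An admissible polygon is \textit{stable} if both functionals
\[
\cJ_\pm(\gamma)=\int_0^X\rho A\Big(\frac12A\gamma'^2+2z_\pm\gamma-\chi\gamma^2\Big)d\xi
\]
are positive on $\cQ\setminus\{0\}$. A \textit{boundary profile} for $P$ is a positive smooth function $w_0$ on $\R$, taken up to translation, with $\int w_0=2B(0)$, such that $w_0/t$ is a smooth positive function of $t\in[0,\infty)$ for both $t=e^{2z_-(0)x}$ and $t=e^{-2z_+(0)x}$.
\end{definition}

The profile records the metric $\frac12w_0(x)(dx^2+d\theta^2)$ that $g$ induces on $\partial M$ transversally to $\cK$. This is the Dirichlet datum of \cite{liliu}. Our first main result is the following.

\begin{theorem}\label{thm:main}
The moment polygon of a toric Hermitian Poincar\'e--Einstein manifold is admissible and stable. Conversely, for every stable admissible polygon $P$ and every boundary profile $w_0$, there is a toric Hermitian Poincar\'e--Einstein manifold with polygon $P$ and profile $w_0$. It is unique up to equivariant isometry.

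Stability holds automatically if $\eps=-1$, if $X^3\le4$, or if $z_-=z_+$.
\end{theorem}

Stability is a real restriction, already on the 4-ball (Remark \ref{rem:unstable}).

We now turn to topology. The edges of $P$ disjoint from $E$ correspond to a chain of holomorphic spheres, which determines $M$ as a toric manifold. The Chen--Teo manifold $Bl_p(\mathbb C\times\mathbb P^1)$ has a chain of two $(-1)$-curves. For $a,e\ge3$ let $P_{a,e}$ be the admissible polygon with $\eps=1$ and this chain, whose top vertex has weights $a,e$ and whose three fixed points lie in $\{\xi\ge1\}$. It is described in Section \ref{subsec:CT}.

\begin{theorem}\label{thm:CT}
The polygon $P_{a,e}$ is stable if $a=e$ or $a+e\ge2501$. Hence, for all such $(a,e)$ and every boundary profile, the Chen--Teo manifold carries a toric Hermitian Poincar\'e--Einstein metric.
\end{theorem}

The ratio $a/e$ plays the role of the Chen--Teo parameter. After rescaling $\xi$, letting $a+e\to\infty$ turns $m$ into $\xi^2$, which is the Ricci-flat form of (A2). Finally we have the following classification of the underlying manifolds.

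\begin{theorem}\label{thm:topology}
Consider toric Hermitian Poincar\'e--Einstein manifolds.
\begin{itemize}
\item A chain occurs with $\eps=-1$ if and only if all its self-intersections are at most $-3$.
\item The chains that occur with $\partial M=S^1\times S^2$ are exactly $(0)$, $(-1,-1)$ and $(-2,-1,-2)$.
\end{itemize}
\end{theorem}

The first statement is a Type II analogue of \cite{cs}. In the second, $(0)$ and $(-1,-1)$ are the Kerr and Chen--Teo manifolds, while the third chain is absent from the Ricci-flat classification \cite{bg,li}.

We note three limits of these results. As in \cite{liliu}, only the transverse part of the conformal infinity is prescribed. We do not prove that the metrics of Theorem \ref{thm:CT} converge to Chen--Teo metrics as $a+e\to\infty$. Also, their novelty lies in the special geometry, since Poincar\'e--Einstein metrics without such structure can be produced on blow-ups by boundary connected sums \cite{mp}.

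\begin{idea}
\
\begin{itemize}
\item Integrating the Toda equation:

The key step of Li \cite{li} is to integrate the Toda equation over the symplectic reduction. By Gauss--Bonnet this gives a linear equation for the total area, which can be solved explicitly. In our setting the solution is the function $A$. We go one step further and integrate over a \textit{part} of the reduction. The fraction $q$ of the area lying in that part solves a scalar elliptic equation. This equation has a maximum principle, even when the linearized Toda equation does not, and a conservation law whose potential is $\cJ_-$. This gives the necessity of stability (Section \ref{sec:necessary}) and a solution over the interior of $P$ (Section \ref{sec:toda}).

\item Compactification:

As in \cite{li}, we then pass to a compact toric surface, here in order to prove regularity. We extend the solution across $\partial M$ in an arbitrary way, and check that its scalar curvature is uniformly stable in the sense of Donaldson \cite{donaldson}. A theorem of Chen--Li--Sheng \cite{cls} provides a smooth metric with the same scalar curvature, and we show that the two metrics agree. No local analysis at the fixed points is needed. See Section \ref{sec:compactification}.

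\item Topology:

Condition (A2) gives a formula for the self-intersection numbers. It replaces the positivity of the anticanonical bundle used in \cite{lebrun95,li}. Theorems \ref{thm:CT} and \ref{thm:topology} are proved in Section \ref{sec:topology}.
\end{itemize}
\end{idea}

\begin{notation}
Gradients, norms and $\Delta=\mathrm{div}\,\nabla$ refer to $g$. A prime denotes the derivative of a function of one variable. Indices $i,k$ refer to the coordinates $(\xi,y)$. Subscripts $\xi,x$ on $w,v,b,W,Q,q,r,\psi,y,\beta$ refer to the coordinates $(\xi,x)$ introduced below. The lattice length measure on rational edges is $d\sigma$. It equals $z_\pm d\xi$ on the graph of $y_\pm$.
\end{notation}

\section{Preliminaries}

\subsection{The Einstein equation}

The following equation goes back to \cite{derdzinski}; see also \cite{lebrun20}.

\begin{lemma}\label{lem:einstein}
Let $g$ be a K\"ahler metric on a surface and $\xi$ a non-constant Killing potential with $s_g=12\eps\xi$. Then $h=\xi^{-2}g$ satisfies $Ric_h=-6h$ if and only if
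\begin{equation}\label{eq:E}
\tfrac12\xi\Delta\xi-|\nabla\xi|^2=-p(\xi).
\end{equation}
\end{lemma}

\begin{proof}
Since $s_h=\xi^2s_g+6\xi\Delta\xi-12|\nabla\xi|^2$, equation \eqref{eq:E} says $s_h=-24$. The trace-free Ricci tensor of $h$ is $\xi^{-1}T$, where $T=\xi Ric_0+2\mathrm{Hess}_0\xi$. Bochner's formula $d\Delta\xi=-2Ric(\nabla\xi,\cdot)$ gives $T(\nabla\xi,\cdot)=-\frac1{12}ds_h$. As $T$ is trace-free and $J$-invariant, its eigenvalues have the form $(t,t,-t,-t)$. So $T=0$ when $s_h$ is constant.
\end{proof}

\subsection{Toric geometry and the Toda ansatz}

We use action-angle coordinates \cite{guillemin,abreu,donaldson}. A toric K\"ahler metric is given by a strictly convex \textit{symplectic potential} $u(\xi,y)$, and we write $(H^{ik})=(u_{ik})^{-1}$. Smoothness along the toric divisors is equivalent to the \textit{Guillemin conditions}: $u-\frac12\sum\ell\log\ell$ is smooth, where $\ell$ runs over the primitive defining functions of the edges, and $u$ has positive second derivative along each open edge. Put
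\[
x=\frac{\partial u}{\partial y},\qquad \psi(\xi,x)=xy-u,\qquad W=|\nabla\xi|^{-2},\qquad w=e^v=\det H,\qquad b=Ww .
\]
Then $\psi_x=y$, $\psi_{xx}=b$ and $\psi_{\xi\xi}=-W$. The metric on the orbit space is $Wd\xi^2+b\,dx^2$, and $d\mu=b\,d\xi\,dx$. This is LeBrun's ansatz \cite{lebrun91} with one more symmetry. We have $\Delta f=b^{-1}(\partial_\xi(w\partial_\xi f)+\partial_x^2f)$ and $s_g=-\Delta v$. Since the cofactor matrix of a Hessian is divergence free,
\begin{equation}\label{eq:div}
\mathrm{div}(\nabla f-f\nabla v)=H^{ik}f_{ik}+s_gf,\qquad \langle\nabla\xi,\nabla v\rangle=\Delta\xi .
\end{equation}

Introduce the operators in the variable $\xi$
\[
\cB f=\frac{f-\frac12\xi f'}{p},\qquad Lf=f''+12\eps\xi\,\cB f=\rho^{-1}(\rho f')'+\frac{12\eps\xi}{p}f .
\]
Equation \eqref{eq:E} and the equation $s_g=12\eps\xi$ become
\begin{equation}\label{eq:toda}
b=\cB w,\qquad Lw+v_{xx}=0 .
\end{equation}
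The second is the twisted $SU(\infty)$ Toda equation, as in \cite{liliu,araneda}. A direct computation gives
\begin{equation}\label{eq:identities}
\Big(\frac f{\xi^2}\Big)'=-\frac{2m}{\xi^2}\cB f,\qquad Lf=\frac{2f}{\xi^2}+2m'\cB f-2m(\cB f)',\qquad (Lf)'=-2m(\cB f)'' .
\end{equation}
Hence, for any positive solution $w$ of the Toda equation, $W=\cB w/w$ satisfies
\begin{equation}\label{eq:W}
v_\xi=\frac2\xi-2mW,\qquad (wW)_{\xi\xi}+W_{xx}=0,\qquad W|_{\xi=0}=\frac12 .
\end{equation}

\begin{lemma}\label{lem:A}
Let $P$ be admissible. Then $z_\pm$ are nondecreasing, and $z_\pm'=\mp m\,y_\pm''$ as measures. The function $A$ is $C^{1,1}$ on $[0,X]$ and smooth near $0$. It satisfies $0<A\le C(X-\xi)$ on $[0,X)$, and
\[
\cB A=B,\qquad LA=2\chi .
\]
\end{lemma}

\begin{proof}
By (A1), $m>0$ on $(0,X]$. Consider a vertex on one side, with weight $k$ below and $k'$ above. Then $k-k'=m$ by (A2), and the slope jumps by $1/kk'$ in absolute value by the Delzant condition. This proves the first assertion.

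Near $0$ the function $B$ is affine, and \eqref{eq:A} makes $A$ a polynomial. By \eqref{eq:identities}, $\cB A=B$ and $(LA)'=-2mB''=2\chi'$. At $\xi=X$ we have $LA=2m'B-2mB'$. If the top is an edge, this equals $2\chi$ by (A3). If it is a vertex, then $B=0$, $B'=-z_-z_+$ and $m=z_-^{-1}+z_+^{-1}$ there, with the same result.
\end{proof}

Consequently
\begin{equation}\label{eq:D}
L(Af)=\cD f+2\chi f,\qquad\text{where}\quad \cD f=(\rho A)^{-1}(\rho A^2f')' .
\end{equation}

\subsection{Prescribed scalar curvature on compact toric surfaces}

Let $\hP$ be a compact Delzant polygon and $S\in C^\infty(\hP)$. Define
\[
\cF(f)=2\int_{\partial\hP}f\,d\sigma-\int_{\hP}Sf\,d\mu .
\]
Let $\mathcal C$ be the set of continuous convex functions on $\hP$ that are smooth in the interior, and fix an interior point $o$. The pair $(\hP,S)$ is \textit{uniformly stable} if $\cF$ vanishes on affine functions and there is $\lambda>0$ with $\cF(f)\ge\lambda\int_{\partial\hP}f\,d\sigma$ for all $f\in\mathcal C$ satisfying $f\ge f(o)=0$.

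\begin{theorem}[Chen--Li--Sheng \cite{cls}]\label{thm:cls}
Suppose that $(\hP,S)$ is uniformly stable and that $S$ does not vanish identically on any edge. Then there is a symplectic potential on $\hP$ that satisfies the Guillemin conditions and has scalar curvature $S$.
\end{theorem}

For such a potential, Donaldson's integration by parts \cite{donaldson} gives $\cF(f)=\int H^{ik}f_{ik}\,d\mu$, both for smooth $f$ and for the potential itself.

\section{Necessary conditions and uniqueness}\label{sec:necessary}

In this section $(\overline M,g,\xi)$ is a Hermitian Poincar\'e--Einstein manifold.

\begin{lemma}\label{lem:irrational}
If $\cK$ is not periodic, then $h$ is toric.
\end{lemma}

\begin{proof}
The closure of the flow of $\cK$ is a torus of dimension at least two. It fixes the maximum points of $\xi$, so it embeds in $U(2)$. Hence it is a 2-torus and these points are isolated. The function $\xi$ is Morse--Bott with even indices, so $M$ is simply connected and the action is Hamiltonian.
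\end{proof}

Now assume that $h$ is toric. By \eqref{eq:E}, $|\nabla\xi|^2=2$ on $\partial M$. By the convexity theorem for proper moment maps \cite{lmtw}, the moment image is a polygon $P$, and $\partial M$ maps onto $E$. The potential satisfies the Guillemin conditions on the other edges. So along an open edge in the graph of $y_\mp$, both $e^{\pm2z_\mp x}$ and $w$ are smooth defining functions. In particular $v_x\to\pm2z_\mp$ as $x\to\mp\infty$. The boundary profile is $w_0=w(0,\cdot)=2b(0,\cdot)$.

\begin{proposition}\label{prop:necessary}
The polygon $P$ is admissible and stable.
\end{proposition}

\begin{proof}
At a fixed point the eigenvalues of $\mathrm{Hess}\,\xi$ are $d\xi(\mathbf e_1)$ and $d\xi(\mathbf e_2)$, each twice. So (A2) is equation \eqref{eq:E} at that point. At the top it gives $m(X)>0$, which is (A1).

We integrate \eqref{eq:toda} over $x\in\R$. The function $\int w\,dx=\int|\nabla\xi|^2dy$ vanishes at $X$ and is mapped to $B$ by $\cB$. So it equals $A$. The Toda equation then gives $LA=2\chi$, which at $\xi=X$ is (A3).

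Next we integrate only up to $x$. Put $Q=\int_{-\infty}^xw$, $q=Q/A$ and $r=q_x$. Then
\begin{equation}\label{eq:Q}
LQ+v_x=2z_-,\qquad\text{that is,}\qquad \cD q+\frac{q_{xx}}{q_x}=2z_--2\chi q .
\end{equation}
We use the lines $x=const$ as a field of extremals in the sense of Weierstrass. Regard $q_\xi$ and $r$ as functions of $(\xi,q)$, and set
\[
\Psi(\xi,\gamma)=\rho A^2\int_0^\gamma q_\xi\,dq .
\]
We claim that, away from the levels of the vertices,
\[
\partial_\gamma\Psi=\rho A^2q_\xi,\qquad \partial_\xi\Psi=\rho A\Big(-\frac12Aq_\xi^2+2z_-\gamma-\chi\gamma^2-r\Big).
\]
Both sides of the second formula vanish at $\gamma=0$. By \eqref{eq:Q}, both have $\gamma$-derivative $\rho A(2z_--2\chi\gamma-r_x/r-Aq_\xi r_\xi/r)$. This proves the claim.

Since $0\le\cB Q\le B$, the function $Aq_\xi=Q_\xi-A'q$ is bounded. So $\Psi$ is continuous and $|\Psi|\le CA$. For $\gamma\in\cQ$, the function $\Psi(\xi,\gamma(\xi))$ therefore vanishes at both ends of $[0,X]$. Subtracting its derivative from the integrand of $\cJ_-$, we obtain
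\[
\cJ_-(\gamma)=\int_0^X\rho A\Big(\frac12A(\gamma'-q_\xi)^2+r\Big)d\xi .
\]
As $r>0$ where $0<\gamma<1$, this is positive unless $\gamma\equiv0$. Reflecting $y$ gives the statement for $\cJ_+$.
\end{proof}

\begin{proposition}\label{prop:unique}
The metric is determined by $P$ and $w_0$.
\end{proposition}

\begin{proof}
Let $u_1,u_2$ be two potentials with these data. On $E$ we have $dy=\frac12w_0\,dx$, which determines the potential there up to an affine function. So we may assume that the smooth function $f=u_1-u_2$ vanishes on $E$.

Integrate $(H_1-H_2)^{ik}f_{ik}$ by parts twice. The interior term vanishes because the scalar curvatures agree. The terms on the edges other than $E$ cancel by the Guillemin conditions. Those on $E$ vanish because $f=0$ and $H_1^{\xi\xi}=H_2^{\xi\xi}=2$ there. Thus
\[
\int_P\big(\mathrm{tr}(H_1H_2^{-1})+\mathrm{tr}(H_2H_1^{-1})-4\big)\,d\mu=0 .
\]
The integrand is nonnegative and vanishes only where $H_1=H_2$.
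\end{proof}

We end this section with a criterion for stability.

\begin{lemma}\label{lem:hardy}
Let $P$ be admissible. Suppose there is a positive, locally $C^{1,1}$ function $\gamma_*$ on $(0,X)$ with $\cD\gamma_*+2(z_+-z_-)\gamma_*\le0$. Then $\cJ_->0$ on $\cQ\setminus\{0\}$. In particular $P$ is stable if $\eps=-1$, if $X^3\le4$, or if $z_-=z_+$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:split}
\cJ_-(\gamma)=\int\rho A\Big(\frac12A\gamma'^2-(z_+-z_-)\gamma^2\Big)d\xi+\int2\rho Az_-\gamma(1-\gamma)\,d\xi .
\end{equation}
For compactly supported $\gamma$, writing $\gamma=\gamma_*\cdot(\gamma/\gamma_*)$ shows that the first integral is nonnegative. This extends to $\cQ$ by cutting off, because $\gamma(0)=0$ and $A\le C(X-\xi)$. The second integral is positive unless $\gamma\equiv0$.

If $z_-=z_+$, take $\gamma_*=1$. In the other two cases $\phi=4\xi-\eps\xi^4$ is positive on $(0,X)$, and $L\phi=0$. By \eqref{eq:D}, $\gamma_*=\phi/A$ works for both $\cJ_-$ and $\cJ_+$.
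\end{proof}

\section{Solving the Toda equation}\label{sec:toda}

Fix a stable admissible polygon $P$ and a boundary profile $w_0$. Put $\kappa=\min(z_-(0),z_+(0))$. In this section we prove the following.

\begin{theorem}\label{thm:toda}
There is a smooth positive solution $w$ of the Toda equation on $[0,X)\times\R$ with $w(0,\cdot)=w_0$ and $W>0$. It has the following properties.
\begin{itemize}
\item[(a)] The function $Q=\int_{-\infty}^xw$ solves \eqref{eq:Q}, and $0\le Q\le Ce^{\kappa x}$, $0\le A-Q\le Ce^{-\kappa x}$.
\item[(b)] For each compact interval $I\subset(0,X)$ we have $|v|\le C_I(1+|x|)$ on $I\times\R$.
\item[(c)] There is $\delta>0$ such that $w/t$ and $W$ are smooth positive functions of $(\xi,t)\in[0,\delta]\times[0,\infty)$, for both $t=e^{2z_-(0)x}$ and $t=e^{-2z_+(0)x}$.
\end{itemize}
\end{theorem}

\subsection{The truncated problem}

For large $j$, let $X_j=X-1/j$ and $\Omega_j=[0,X_j]\times[-j,j]$. We call $\{\xi=0\}$ the bottom of $\Omega_j$, $\{\xi=X_j\}$ the top, and $\{x=\pm j\}$ the sides.

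Replace $z_\pm$ by smooth nondecreasing functions $z^j_\pm$ that differ from them only near the jumps. Let $A_j$ be the solution of $LA_j=2(z_-^j+z_+^j)$ that equals $A$ near $0$. By making the modification small enough, we arrange that $\sup_{[0,X_j]}|A_j/A-1|\to0$, that $\cB A_j>0$ on $[0,X_j]$, and that $A_j'(X_j)<0$.

We also cut off the higher order terms of $\log w_0$ on intervals of length one at $x=\pm j$, and renormalize. This gives functions $w_0^j$ on $[-j,j]$ with integral $A(0)$, such that $w_0^j/w_0\to1$ uniformly and locally smoothly, and
\begin{equation}\label{eq:profile}
(\log w_0^j)'=\pm2z_\mp(0)\ \text{ near }x=\mp j,\qquad |(\log w_0^j)'|\le C,\qquad |(\log w_0^j)''|\le C_0w_0^j .
\end{equation}
The constants are independent of $j$. We drop the index $j$ from $A,z_\pm,\chi,\cD,w_0$ when no confusion can arise. Put $q_0(x)=A(0)^{-1}\int_{-j}^xw_0$.

\begin{proposition}\label{prop:truncated}
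There is a solution $q$ of \eqref{eq:Q} on $\Omega_j$, with $r=q_x$ positive and of class $C^{2,\alpha}$, such that
\[
q(\xi,-j)=0,\qquad q(\xi,j)=1,\qquad q(0,x)=q_0(x),\qquad q_\xi(X_j,x)=0 .
\]
\end{proposition}

\begin{proof}
We use the continuity method. For $t\in[0,1]$ consider
\begin{equation}\label{eq:path}
\cD q+\frac{q_{xx}}{q_x}=t(2z_--2\chi q),
\end{equation}
with $q(0,\cdot)$ equal to the normalized primitive of $(w_0)^t$ and the other boundary conditions unchanged. We work with functions that have two derivatives in $L^4$ and satisfy $q_x>0$. For $t=0$ an affine function of $x$ is a solution. For any solution, $r$ is a weak solution of
\begin{equation}\label{eq:r}
\cD r+(\log r)_{xx}+2t\chi r=0,\qquad (\log r)_x=\pm2tz_\mp\ \text{ at }x=\mp j,\qquad r_\xi=0\ \text{ at }\xi=X_j .
\end{equation}
The boundary conditions are compatible at the corners, by \eqref{eq:profile} and because $z_\pm$ is constant near $X_j$. So the corners can be removed by reflection. De Giorgi and Schauder estimates \cite{gt} show that $r\in C^{2,\alpha}$, with a bound depending on $\min r$ and $\max r$.

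\medskip\noindent\textbf{Step 1: openness.} The linearization $\varphi\mapsto\cD\varphi+(\varphi_x/r)_x+2t\chi\varphi$ is Fredholm of index zero. By \eqref{eq:r} it annihilates the positive function $r$. If $\varphi$ is in the kernel, then $\varphi/r$ solves an elliptic equation without zeroth order term. It vanishes on the bottom and sides, and has zero normal derivative on the top. Hence $\varphi=0$.

\medskip\noindent\textbf{Step 2: bounds for $r$ on the sides.} Fix $N>2\max\chi$. Since $0\le q\le1$, the right side of \eqref{eq:path} lies in $(-N,N)$. Let $\varphi=c(e^{N(x+j)}-1)$, with $c>0$ so small that $\varphi\le q$ on the bottom and sides. At a negative minimum of $q-\varphi$ we would have $\cD q\ge0$ and $q_{xx}/q_x\ge N$, which is impossible. This applies on the top as well, since $q_\xi=0$ there. So $q\ge\varphi$. In the same way $q\le C(1-e^{-N(x+j)})$. Therefore $cN\le r\le CN$ at $x=-j$. The other side is symmetric.

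\medskip\noindent\textbf{Step 3: bounds for $r$ inside.} Let $t>0$. By \eqref{eq:r}, $r$ attains its minimum on the bottom or the sides. Suppose $G=r/(1+q)$ attains its maximum elsewhere. At that point $(\log r)_x=G$, $(\log r)_{xx}\le0$ and $\cD r\le G\,\cD q$. Equations \eqref{eq:path} and \eqref{eq:r} give
\[
0\le G\big(t(2z_--2\chi q)-G\big)+2t\chi G(1+q),
\]
so $G\le2z_-+2\chi$. Thus $r$ is bounded above and away from zero, which proves closedness.
\end{proof}

The function $w=Ar$ solves the Toda equation on $\Omega_j$. We write $Q=Aq$.

\begin{lemma}\label{lem:monotone}
We have $W\ge0$ on $\Omega_j$. Equivalently, $w/\xi^2$ is nonincreasing in $\xi$.
\end{lemma}

\begin{proof}
On the bottom $W=\frac12$, and on the top $W=\cB A/A>0$. On the sides, \eqref{eq:W} and \eqref{eq:r} show that the outward normal derivative of $W$ is $z_\pm'/m\ge0$. Let $W^-=\max(-W,0)$. By \eqref{eq:W} and Kato's inequality, $(wW^-)_{\xi\xi}+(W^-)_{xx}\ge0$. Integrating in $x$, we see that $\int wW^-dx$ is a convex function of $\xi$. It is nonnegative and vanishes at both ends, so it is zero.
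\end{proof}

\subsection{Uniform estimates}

From now on all constants are independent of $j$. Stability is used only in the next proposition, which says that no area escapes to $x=\pm\infty$.

\begin{proposition}\label{prop:decay}
For large $j$ we have $Q\le Ce^{\kappa x}$ and $A-Q\le Ce^{-\kappa x}$.
\end{proposition}

\begin{proof}
By symmetry it is enough to prove the first bound.

\medskip\noindent\textbf{Step 1: $q_\xi(0,x)\ge-C$.} Choose $N$ large and then $\delta$ small, so that $\theta=\xi-N\xi^2$ is positive and satisfies $\cD\theta\le-1$ on $(0,\delta]$. For $M\ge1/\theta(\delta)$, the function $q-q_0+M\theta$ is nonnegative on the boundary of $[0,\delta]\times[-j,j]$. At a negative minimum we would have $\cD q\ge M$ and $q_{xx}/q_x\ge(\log w_0)'\ge-C$. For large $M$ this contradicts \eqref{eq:Q}. Hence $q\ge q_0-M\theta$.

\medskip\noindent\textbf{Step 2: a conservation law.} Let $\cJ^j$ be the functional $\cJ_-$ formed with the truncated data on $[0,X_j]$. Multiplying \eqref{eq:Q} by $\rho Ar$ and integrating in $\xi$ gives
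\[
\frac d{dx}\cJ^j(q(\cdot,x))=\frac d{dx}\int_0^{X_j}\rho Ar\,d\xi-\rho(0)A(0)^2q_\xi(0,x)\,q_0'(x).
\]
Since $q(\cdot,-j)=0$, Step 1 implies
\begin{equation}\label{eq:pohozaev}
\cJ^j(q(\cdot,x))\le\int_0^{X_j}\rho Ar\,d\xi+Cq_0(x).
\end{equation}

\medskip\noindent\textbf{Step 3: smallness.} We claim that for each $\delta>0$ there is $T$ such that $q(\xi,-T)\le\delta$ for all $\xi\le X-\delta$ and all large $j$. If not, the inequality fails along sequences $T_n\to\infty$ and $j_n>T_n$. The integral of $\rho Ar$ over $\Omega_j$ is bounded. So there is $x_n\in[-T_n,-T_n/2]$ at which the right side of \eqref{eq:pohozaev} tends to zero.

The functions $\gamma_n=q(\cdot,x_n)$ are then bounded in $H^1_{loc}([0,X))$, and $\gamma_n(0)\to0$. Since $q$ increases in $x$, we have $\max_{[0,X-\delta]}\gamma_n>\delta$. A subsequence converges locally uniformly to some $\gamma\in\cQ\setminus\{0\}$. By lower semicontinuity $\cJ_-(\gamma)\le0$, contradicting stability.

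\medskip\noindent\textbf{Step 4: decay.} Fix $\delta'>0$ with $\delta'\max|12\xi/p|<\kappa$. By Step 3, and because $A(X)=0$, there is $T$ such that $Q\le\delta'$ for $x\le-T$. Enlarging $T$, we also have $Q(0,x)\le\delta'e^{\kappa(x+T)}$ for $x\le-T$.

Suppose $Q-\delta'e^{\kappa(x+T)}$ has a positive maximum on $\Omega_j\cap\{x\le-T\}$. It is not on the top, where $Q_\xi=A'q<0$. So it is an interior maximum. There $LQ<\kappa$ and $v_x=Q_{xx}/Q_x\le\kappa$, which contradicts $LQ+v_x=2z_-\ge2\kappa$.
\end{proof}

\begin{proposition}\label{prop:bounds}
For each compact interval $I\subset(0,X)$ we have $|v|\le C_I(1+|x|)$ for $\xi\in I$. There is $\delta>0$ such that $C^{-1}w_0\le w\le Cw_0$ for $0\le\xi\le\delta$.
\end{proposition}

\begin{proof}
Take $\varphi\in C_c^\infty(0,X)$ with $\varphi\ge0$ and $\int\varphi=1$, and put $V_\varphi(x)=\int\varphi v\,d\xi$. Let $L^*$ be the formal adjoint of $L$. By \eqref{eq:Q},
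\[
V_\varphi'=2\int\varphi z_--\int Q\,L^*\varphi=-2\int\varphi z_++\int(A-Q)L^*\varphi .
\]
By Proposition \ref{prop:decay}, $V_\varphi(x)=V_\varphi(0)-2|x|\int\varphi z_\pm+O(1)$ for $\pm x\ge0$.

We check that $V_\varphi(0)$ is bounded. Jensen's inequality gives $\int e^{V_\varphi}dx\le\max A$, hence an upper bound. For the lower bound, fix $\xi_1<X$ above the support of $\varphi$. By Proposition \ref{prop:decay}, a fixed bounded interval carries half of $\int w(\xi_1,x)dx=A(\xi_1)$. So it contains a point with $v(\xi_1,x)\ge-C$. By Lemma \ref{lem:monotone}, $V_\varphi(x)\ge-C$ at this point.

Now choose $\varphi_1$ supported below $I$ and $\varphi_2$ supported above $I$. Lemma \ref{lem:monotone} gives $V_{\varphi_2}-C\le v\le V_{\varphi_1}+C$ on $I$. This proves the first assertion. It also shows that $w$ is comparable to $w_0$ on $I$, if $I$ lies below the first jump of $\chi$.

It remains to consider small $\xi$. The ratio $f=w/w_0$ satisfies
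\[
w_0Lf+\partial_x^2\log f+(\log w_0)''=0,
\]
with $f=1$ on the bottom and $\partial_xf=0$ on the sides. For small $\delta$ we have $L(2-\xi^2)\le-1$ on $[0,\delta]$. If $f/(2-\xi^2)$ attains its maximum $M$ over $\{\xi\le\delta\}$ at a point with $0<\xi<\delta$, then $-C_0\le Lf\le-M$ there, by \eqref{eq:profile}. Since $f$ is bounded at $\xi=\delta$, this gives the upper bound.

Finally, at a negative minimum of $f-(1-\xi/2\delta)^2$ on $\{\xi\le2\delta\}$ we would have $\frac1{2\delta^2}-C\le Lf\le C_0$. This is impossible for small $\delta$. So $f\ge\frac14$ for $\xi\le\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:toda}]
By Proposition \ref{prop:bounds} the Toda equation is locally uniformly elliptic. A subsequence therefore converges smoothly on compact subsets of $[0,X)\times\R$. Properties (a) and (b) pass to the limit. We have $W\ge0$, and then $W>0$ by \eqref{eq:W} and the strong maximum principle.

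For (c), let $z=z_-(0)$, $\zeta=e^{z(x+i\theta)}$ and $\omega=w/(z^2|\zeta|^2)$. For $\xi\le\delta$ and $\zeta\ne0$,
\[
L\omega+\Delta_\zeta\log\omega=0,
\]
where $\Delta_\zeta$ is the flat Laplacian. Near the line $\zeta=0$, the function $\omega$ is bounded above and away from zero. This line has zero capacity, so $\omega$ is a weak solution across it. Its boundary values at $\xi=0$ are smooth. Hence $\omega$ is smooth, and by rotational symmetry it is a smooth function of $(\xi,|\zeta|^2)$. So is $W=\cB\omega/\omega$, which is positive after shrinking $\delta$. The other end is symmetric.
\end{proof}

\section{Compactification}\label{sec:compactification}

We now show that the solution $w$ of Theorem \ref{thm:toda} defines a smooth metric.

\subsection{The symplectic potential}

Put $\beta=\cB Q$ and $y=y_-+\beta$, so that $y_x=b>0$. From \eqref{eq:Q}, \eqref{eq:identities} and \eqref{eq:W} we get $\beta_{\xi\xi}=-z_-'/m-W_x$ in the sense of distributions. By Lemma \ref{lem:A}, the singular term cancels $y_-''$. So $y$ is smooth and $y_{\xi\xi}=-W_x$. Hence there is a smooth function $\psi$ on $[0,X)\times\R$ with $\psi_x=y$ and $\psi_{\xi\xi}=-W$.

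The functions $Q/\xi^2$ and $(A-Q)/\xi^2$ decrease in $\xi$, so $0\le\beta\le B$. For a compact interval $I\subset(0,X)$, property (a) and an integration by parts give
\begin{equation}\label{eq:beta}
\int_I\beta\,d\xi\le C_Ie^{\kappa x},\qquad \int_I(B-\beta)\,d\xi\le C_Ie^{-\kappa x}.
\end{equation}
So $y(\xi,\cdot)$ maps $\R$ onto $(y_-(\xi),y_+(\xi))$ for almost every $\xi$. The function
\[
u(\xi,y)=\sup_{x\in\R}\big(xy-\psi(\xi,x)\big)
\]
is convex, because $\psi$ is concave in $\xi$. It is finite almost everywhere in $P$, hence on the whole interior. It follows that $y(\xi,\cdot)$ is onto for every $\xi$. Thus $u$ is smooth and strictly convex in the interior of $P$, and its metric satisfies \eqref{eq:toda}.

\begin{lemma}\label{lem:u}
The potential $u$ is continuous on $P$. For $\xi\le\delta$ it is smooth up to $E$ and satisfies the Guillemin conditions on the two edges adjacent to $E$.
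\end{lemma}

\begin{proof}
Let $\xi\le\delta$, $z=z_-(0)$ and $t=e^{2zx}$. By (c), the primitive defining function $\ell=(y-y_-)/z$ is $t$ times a smooth positive function of $(\xi,t)$, and $\psi-xy_-$ is smooth in $(\xi,t)$. Hence $u-\frac12\ell\log\ell$ is smooth. The second derivative of $u$ along the edge is $W>0$. The other edge is symmetric.

For $\xi\ge\delta$, put $\widehat w=w/\xi^2$ and $\tau=\log(\widehat w(\delta,x)/\widehat w(\xi,x))\ge0$. By \eqref{eq:W}, $\partial_\xi\tau=2mW$. Therefore, for fixed $x$,
\begin{equation}\label{eq:tau}
|\psi_\xi|\le C(1+|x|+\tau),\qquad b\,d\xi\le Cw_0(x)e^{-\tau}d\tau .
\end{equation}
The Euclidean gradient of $u$ is $(-\psi_\xi,x)$. By \eqref{eq:tau} it lies in $L^3(P\cap\{\xi\ge\delta\})$. Morrey's inequality shows that $u$ is continuous up to the boundary.
\end{proof}

\subsection{Extension to a compact toric surface}

Prolong the two edges adjacent to $E$ slightly into $\{\xi<0\}$, and extend $u$ so that it stays convex and satisfies the Guillemin conditions on them. Close the polygon by a rational edge in $\{\xi<0\}$, and cut the two new corners finitely many times. This gives a compact Delzant polygon $\hP$ with $\hP\cap\{\xi\ge0\}=P$.

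For each new edge $\{\ell=0\}$, add to $u$ a convex function of $\ell$ that vanishes on $P$ and equals $\frac12\ell\log\ell$ plus an affine function near $\ell=0$. We still write $u$ for the result. It satisfies the Guillemin conditions on $\hP\cap\{\xi\le\delta\}$.

The scalar curvature $S$ of $u$ equals $12\eps\xi$ on $P$, so it is smooth on all of $\hP$. After a small perturbation of $u$ in $\{\xi<0\}$, $S$ does not vanish identically on any edge. Let $\cF$ be the functional of $(\hP,S)$.

\begin{lemma}\label{lem:green}
Let $\eta\in C_c^\infty(0,X)$ be a function of $\xi$. Suppose $f$ is smooth on $\hP$, or $f=u$. Then
\[
\lim_{T\to\infty}\int_{|x|<T}\Big(\eta\,(H^{ik}f_{ik}+Sf)+\eta'\big(\langle\nabla\xi,\nabla f\rangle-f\Delta\xi\big)\Big)d\mu=2\int_{\partial P}\eta f\,d\sigma .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:div}, the integral equals the difference of the values of $\int\eta\,(\partial_xf-fv_x)\,d\xi$ at $x=T$ and $x=-T$. We treat $x=-T$; the other end is symmetric.

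On the support of $\eta$ we have $|\partial_xf|\le C(1+|x|)b$. So the term $\partial_xf$ contributes zero in the limit, by \eqref{eq:tau}. Next, $v_x=2z_--LQ$, and the term $2z_-$ gives the right side. It remains to show that $\int\eta fLQ\,d\xi\to0$. By \eqref{eq:identities},
\[
LQ=2Q/\xi^2+2m'\beta-2m\beta_\xi .
\]
The first two terms are handled by (a) and \eqref{eq:beta}. For the third, fix $x$ and write $f=F(\xi,\beta)$. Here $F(\xi,s)=f(\xi,y_-(\xi)+s)$ if $f$ is smooth, and $F(\xi,s)=x(y_-(\xi)+s)-\psi(\xi,x)$ if $f=u$. In both cases $|F|+|\partial_\xi F|\le C(1+|x|)$, by (b) and \eqref{eq:tau}. Then
\[
\int\eta mF(\xi,\beta)\beta_\xi\,d\xi=-\int\!\!\int_0^\beta\partial_\xi(\eta mF)\,ds\,d\xi=O\big((1+|x|)e^{\kappa x}\big).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:weak}
We have $\int_{\hP}H^{ik}f_{ik}\,d\mu=\cF(f)$ for all smooth $f$ and for $f=u$. For $f\in\mathcal C$ we have $\int_{\hP}H^{ik}f_{ik}\,d\mu\le\cF(f)$.
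\end{proposition}

\begin{proof}
On $\{\xi\le\delta\}$ the metric is smooth, and the usual integration by parts applies. So Lemma \ref{lem:green} also holds on $\hP$, for cutoffs $\eta(\xi)$ that only vanish near $X$. Take $\eta=\eta_d$ equal to $1$ for $\xi\le X-2d$ and to $0$ for $\xi\ge X-d$, with $-2/d\le\eta'\le0$. Since $\int|\nabla\xi|^2dy=A\le C(X-\xi)$ and $\Delta\xi=2|\nabla\xi|^2/\xi-2m$, we have
\begin{equation}\label{eq:cutoff}
\int\eta'^2|\nabla\xi|^2d\mu\le C,\qquad\int|\eta'\Delta\xi|\,d\mu\le C .
\end{equation}
Apply the lemma with the cutoff $\eta^2$ and $f=y^2/2$. By Cauchy--Schwarz and \eqref{eq:cutoff}, $\int\eta^2H^{yy}d\mu\le C$. So $H$ is integrable on $\hP$.

Now let $f$ be as in the lemma, and assume $|\nabla f|\in L^2$. As $d\to0$, Cauchy--Schwarz and \eqref{eq:cutoff} give $\int\eta'\langle\nabla\xi,\nabla f\rangle\,d\mu\to0$. Also
\[
\int\eta'f\Delta\xi\,d\mu\longrightarrow2m(X)\int_{\{\xi=X\}}f\,dy .
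\]
If the top is a vertex, this is zero. If it is an edge, then the two adjacent edges have weight $m(X)$ by (A2), so $m(X)\,dy=d\sigma$ on it. In either case we obtain the identity for $f$. This covers all smooth $f$.

A function $f\in\mathcal C$ is the uniform limit of its dilates about $o$, which are smooth and convex on $\hP$. Fatou's lemma gives the inequality. Apply it to $(u-\min u)^2/2$. This shows that $|\nabla u|\in L^2$, so the identity holds for $f=u$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:necessary} and \ref{prop:unique} and Lemma \ref{lem:hardy}, only existence remains.

We first show that $(\hP,S)$ is uniformly stable. By Proposition \ref{prop:weak}, $\cF$ vanishes on affine functions and is nonnegative on $\mathcal C$. Suppose that $f_n\in\mathcal C$ satisfy $f_n\ge f_n(o)=0$, $\int_{\partial\hP}f_n\,d\sigma=1$ and $\cF(f_n)\to0$. A subsequence converges locally uniformly in the interior and in $L^1(\hP)$; see \cite[Section 5]{donaldson}. Since $H$ is positive definite in the interior, Proposition \ref{prop:weak} shows that the limit is affine, hence zero. But then $\cF(f_n)\to2$, a contradiction.

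Let $\widehat u$ be the potential given by Theorem \ref{thm:cls}, with inverse Hessian $\widehat H$. Then $\cF(\widehat u)=2\mu(\hP)$. Proposition \ref{prop:weak} gives $\cF(u)=2\mu(\hP)$. The inequality in that proposition holds for $\widehat H$ too, by the same dilation argument. Therefore
\[
\int_{\hP}\big(H^{ik}\widehat u_{ik}+\widehat H^{ik}u_{ik}-4\big)\,d\mu\le\cF(\widehat u)+\cF(u)-4\mu(\hP)=0 .
\]
The integrand is nonnegative and vanishes only where $H=\widehat H$. So $u$ and $\widehat u$ differ by an affine function, and $u$ defines a smooth K\"ahler metric $g$ on the toric surface of $\hP$.

On $\overline M=\{\xi\ge0\}$ this metric satisfies $s_g=12\eps\xi$ and \eqref{eq:E}. By Lemma \ref{lem:einstein}, $h=\xi^{-2}g$ is Poincar\'e--Einstein. It is not anti-self-dual because $s_g\ne0$. Its polygon is $P$ and its profile is $w_0$.
\end{proof}

\section{Topology and examples}\label{sec:topology}

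\subsection{Self-intersection numbers}

Let $P$ be admissible. Consider an edge disjoint from $E$, with lattice length $l$ and endpoints at levels $\xi_1\le\xi_2$. Let $C$ be the corresponding sphere. The primitive vectors of consecutive edges satisfy $\mathbf e_{i-1}+\mathbf e_{i+1}=-C^2\,\mathbf e_i$. Applying $d\xi$ and using (A2) at both endpoints, we find
\begin{equation}\label{eq:adjunction}
2+C^2=l\,\frac{m(\xi_2)-m(\xi_1)}{\xi_2-\xi_1}.
\end{equation}
For a top edge the quotient is read as $m'(X)$. In that case $\chi=2/k$, $B=l/k$ and $B'=C^2/k^2$ at $X$, where $k=m(X)$, so \eqref{eq:adjunction} is equivalent to (A3).

\begin{proof}[Proof of Theorem \ref{thm:topology}]
Let $\eps=-1$. Then $m$ is a decreasing bijection from $(0,2^{1/3})$ to $(0,\infty)$ with $m'<0$, so \eqref{eq:adjunction} gives $C^2\le-3$.

Conversely, take a chain with all $C_i^2\le-3$. Choose one of its fixed points as the top vertex, with any weights $a,e>0$. Going down one side, the weights satisfy $k_{i+1}=-C_i^2k_i-k_{i-1}$, with $k_0=a$ and $k_{-1}=-e$. The differences $k_i-k_{i-1}$ start at $a+e$ and increase strictly. So (A2) assigns strictly decreasing levels to the vertices, and likewise on the other side. The chain is the minimal resolution of a strictly convex cone, so the two sides diverge all the way down to $\xi=0$. We obtain an admissible polygon, and Theorem \ref{thm:main} applies.

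Now let $\partial M=S^1\times S^2$. Then the two edges adjacent to $E$ are parallel. So the chain is a fiber of a ruling: it is either $(0)$, or it consists of negative curves, contains a $(-1)$-curve and contracts to $(0)$. It is not negative definite, so $\eps=1$. In this case $m$ is strictly convex, with its minimum at $\xi=1$.

The weights increase downwards. By the recursion for the weights, an edge with $C^2\ge-1$ must be the top edge or must end at a top vertex. So there are at most two $(-1)$-curves, and if there are two then they are adjacent. In that case they already form a whole fiber, and the chain is $(-1,-1)$.

Suppose there is exactly one $(-1)$-curve $C_0$. We claim that every $(-2)$-curve meets $C_0$. By \eqref{eq:adjunction}, a $(-2)$-curve has $\xi_1<1<\xi_2$. If it ends at a top vertex, the other edge there is $C_0$. Otherwise the next edge above it has $C^2>-2$ by \eqref{eq:adjunction}, and so is $C_0$. This proves the claim.

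If $C_0$ meets two $(-2)$-curves, these three curves form a whole fiber, and the chain is $(-2,-1,-2)$. If not, then contracting $C_0$ gives either a chain with all $C^2\le-2$, or a shorter chain of the same kind. The latter means one $(-1)$-curve and at most one $(-2)$-curve, adjacent to it, with all other curves satisfying $C^2\le-3$. By induction the chain is negative definite, a contradiction.

It remains to realize the three chains. Fix $X>1$ and put $k=m(X)$.
\begin{itemize}
\item For $(0)$, take a top edge with $l=2/m'(X)$ and parallel sides of weight $k$.
\item For $(-1,-1)$, take $P_{a,a}$ as described below.
\item For $(-2,-1,-2)$, take a top edge with $C^2=-1$ and $l=1/m'(X)$. Both sides have weight $k$ down to the level $\xi_1<1$ with $m(\xi_1)=k$, and weight $2k$ below it.
\end{itemize}
These polygons are admissible and have $z_-=z_+$, so they are stable.
\end{proof}

\subsection{The Chen--Teo manifold}\label{subsec:CT}

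Let $\eps=1$ and $a\ge e\ge3$, and put $c=a+e$. Define $1\le\xi_-\le\xi_+<X$ by
\[
m(\xi_-)=e,\qquad m(\xi_+)=a,\qquad m(X)=c .
\]
The polygon $P_{a,e}$ has a top vertex at level $X$. The graph of $y_-$ has weight $a$ above $\xi_-$ and weight $c$ below. The graph of $y_+$ has weight $e$ above $\xi_+$ and weight $c$ below. Then (A2) holds, and both spheres are $(-1)$-curves. The width $B$ is constant on $[0,\xi_-]$ and decreasing afterwards, with $B'=-1/ae$ on $(\xi_+,X)$.

\begin{proof}[Proof of Theorem \ref{thm:CT}]
If $a=e$ then $z_-=z_+$. So assume $c\ge2501$. Then $X\ge50$ and $c>X^2$.

\medskip\noindent\textbf{Step 1: an estimate.} Put
\[
\nu=\xi^2/A,\qquad R(\xi)=\int_0^\xi\frac{d\tau}{\rho A^2},\qquad K=\pi\sqrt{2X}.
\]
By \eqref{eq:identities}, $\nu$ is increasing and $\rho A^2\nu'=2B/m$. Since $m'<2X$ on $[1,X]$, we have $X-\xi_+>e/2X$. Hence $B\ge1/(2aX)$ on $[0,\xi_+]$.

On $[0,1]$ we have $A=\frac2c(\xi^2+\lambda(1-\xi^3))$, where $\lambda=cB(0)\ge1/2X$. Integrating by parts,
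\[
\int_0^1m\nu'\,d\xi=\nu(1)\Big(3+\int_0^1\frac{2(1-\xi^3)}{\xi^2+\lambda(1-\xi^3)}\,d\xi\Big)\le\nu(1)\Big(3+\frac\pi{\sqrt\lambda}\Big)\le\nu(1)(3+K).
\]
Now $R=\int m\nu'/2B$, the function $B$ is nonincreasing, and $m$ is increasing on $[1,X]$. Therefore
\begin{equation}\label{eq:R}
2BR\le m\nu-\nu(1)(m-3-K)\qquad\text{on }[1,\xi_+].
\end{equation}

\medskip\noindent\textbf{Step 2: $\cJ_->0$.} Let $\gamma_*=\nu$ on $[\xi_+,X)$. Extend it to $[0,\xi_+]$ as a $C^1$ function with $\cD\gamma_*=0$. It is increasing, and $\gamma_*(0)$ is the value of $\nu-2BR/m$ at $\xi_+$. This is positive by \eqref{eq:R}, because $m(\xi_+)=a>X^2/2>3+K$.

On $(0,\xi_+)$ we have $z_+\le z_-$, so the inequality of Lemma \ref{lem:hardy} holds there. The equation $LA=2\chi$ reads $1/\nu=\chi-m'B+mB'$. Just above $\xi_+$ this gives $1/\nu\le\frac1a+\frac1e-\frac1e=z_-$. Since $\nu$ is increasing, $z_-\nu\ge1$ on all of $(\xi_+,X)$. From $L(\xi^2)=2$ and \eqref{eq:D},
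\[
\cD\nu=2-2\chi\nu\le-2z_+\nu .
\]
So Lemma \ref{lem:hardy} applies.

\medskip\noindent\textbf{Step 3: $\cJ_+>0$.} The function $z_--z_+$ is positive only on $(\xi_-,\xi_+)$, where it equals $e/ac$. For $\gamma\in\cQ$, Cauchy--Schwarz gives $\gamma(\xi)^2\le R(\xi)\int\rho A^2\gamma'^2$. By the analogue of \eqref{eq:split} for $\cJ_+$, it suffices to show that
\[
I:=\frac{2e}{ac}\int_{\xi_-}^{\xi_+}\rho AR\,d\xi\le1 .
\]
By \eqref{eq:R}, $2AR\le\xi^2(m+K)/B\le2aX\xi^2(m+K)$. Moreover $\rho\xi^2m\le\xi^{-2}$, and $\int_{\xi_-}^\infty\rho\xi^2d\xi=1/(3e\xi_-)$. Using $e=\xi_-^2+2/\xi_-$, we conclude that
\[
I\le\frac{2X}c\Big(e\Big(\frac1{\xi_-}-\frac1{\xi_+}\Big)+\frac K3\Big)\le\frac2X\Big(\frac{\xi_+}4+2+\frac K3\Big)\le\frac12+\frac{4+\frac{2\pi}3\sqrt{2X}}X .
\]
The last expression is less than $1$ for $X\ge50$.
\end{proof}

\begin{remark}\label{rem:unstable}
Not every admissible polygon is stable. Let $\eps=1$, and let $P$ be the triangle with $z_-=1/a$, $z_+=1/e$ and $m(X)=a+e$, so that $\overline M$ is the 4-ball. Then
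\[
A=\frac{(X-\xi)^2(\xi^2+2/X)}{ae}.
\]
Fix $\alpha=e/(a+e)<\frac12$ and $\gamma=\min(1,\xi/\delta)$. As $a+e\to\infty$,
\[
\chi^{-2}\cJ_-(\gamma)\longrightarrow\int_0^\infty\rho\,\xi^2\Big(\frac12\xi^2\gamma'^2+2\alpha\gamma-\gamma^2\Big)d\xi .
\]
As $\delta\to0$, the right side tends to $(2\alpha-1)/6<0$. So for a fixed ratio $a/e\ne1$ and large $a+e$, no boundary profile can be filled in with this polygon.
\end{remark}

\end{document}
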